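\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\title{On derived equivalent unirational 3-folds \\ that are not birational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand \C {\mathbb C}
\newcommand \Z {\mathbb Z}
\renewcommand \O {\mathcal O}
\renewcommand \P {\mathbb P}
\newcommand \cP {\mathcal P}
\newcommand \cQ {\mathcal Q}
\renewcommand \phi {\varphi}

\DeclareMathOperator \Br {Br}
\DeclareMathOperator \Hilb {Hilb}
\DeclareMathOperator \Pic {Pic}
\DeclareMathOperator \SL {SL}

\newtheorem* {main_thm*} {Main Theorem}
\newtheorem {thm} {Theorem} [section]
\newtheorem {prop} [thm] {Proposition}
\newtheorem {lem} [thm] {Lemma}
\theoremstyle {remark}
\newtheorem {rmk} [thm] {Remark}
\newtheorem* {rmks*} {Remarks}

\renewcommand \labelenumi {(\alph{enumi})}

\begin{document}

\maketitle

\begin{abstract}
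We show that the derived category of a rationally connected complex 3-fold does not determine its birational type. For every $N$ we construct $N$ smooth projective unirational 3-folds that are deformation equivalent and derived equivalent, but pairwise non-birational. No such examples can exist in lower dimension. The 3-folds are crepant resolutions of quotients of a single variety by different actions of a single finite group, and we tell them apart using Sarkisov's rigidity theorem for conic bundles.
\end{abstract}

\section*{Introduction}

Let $X$ and $Y$ be smooth, projective, rationally connected 3-folds over $\C$. Here are four ways in which they might agree, from strongest to weakest:
\begin{enumerate}
\renewcommand \theenumi {(\roman{enumi})}
\renewcommand \labelenumi \theenumi
\item \label{iso} $X \cong Y$.
\item \label{Keq} $X$ and $Y$ are K-equivalent.\footnote{That is, some smooth projective 3-fold maps birationally onto both, in such a way that $K_X$ and $K_Y$ pull back to the same class.}
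\item \label{der} $D^b(X) \cong D^b(Y)$.
\item \label{H3} $H^3(X,\Z) \cong H^3(Y,\Z)$ as Hodge structures, torsion included.
\end{enumerate}
That \ref{Keq} implies \ref{der} is a theorem of Bridgeland \cite{bridgeland_flops} and Kawamata \cite{kawamata}. That \ref{der} implies \ref{H3} comes from the derived invariance of topological K-theory, whose odd part is just $H^3$ for these varieties; compare \cite{addington}.

Birationality has no obvious place in this list. It follows from \ref{Keq}. It does not imply \ref{der}, as one sees by blowing up a point. It does not follow from \ref{H3}, since Sarkisov \cite{sarkisov2} found irrational conic bundles with $H^3 = 0$. The remaining question is whether it follows from \ref{der}:
\begin{center}
\emph{Are derived equivalent rationally connected 3-folds birational?}
\end{center}

For other kinds of varieties the answer is known to be no. There are non-birational derived equivalent Calabi--Yau 3-folds, due to Borisov and C\u{a}ld\u{a}raru \cite{bc}, and even deformation equivalent ones, due to Ottem and Rennemo \cite{or} and Borisov, C\u{a}ld\u{a}raru, and Perry \cite{bcp}. Uehara \cite{uehara2} gave examples of Kodaira dimension 1. One can get uniruled examples by taking products with $\P^1$, but they are distinguished by their maximal rationally connected quotients.

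In the rationally connected case, where derived categories are most often used to study birational geometry \cite{kuznetsov}, the evidence has pointed the other way. If $-K_X$ is ample then \ref{der} implies \ref{iso}, by Bondal and Orlov \cite{bo}, and if $-K_X$ is big then \ref{der} implies \ref{Keq}, by Kawamata \cite{kawamata}. Uehara \cite{uehara1} showed that rational elliptic surfaces can be derived equivalent without being isomorphic, but of course they are birational. For Fano 3-folds one hopes to recover the birational type from a single semiorthogonal component; see \cite{ps} for a survey. Elagin, Schneider, and Shinder \cite{ess} conjecture a statement of this kind for geometrically rational surfaces over perfect fields, and prove it for a large class of them. Huybrechts' analogous conjecture for cubic 4-folds has recently been reported to fail, by work of Baji described in \cite{report}, but there only the Kuznetsov components are equivalent, not the whole derived categories.

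We answer the question in the negative.

\begin{main_thm*}
Let $m \ge 4$ be an even integer. There are smooth complex projective 3-folds $X_k$, indexed by $k \in (\Z/m)^\times$, with the following properties.
\begin{enumerate}
\item They are unirational.
\item They are all deformation equivalent, and hence diffeomorphic.
\item They are all derived equivalent.
\item $X_k$ is birational to $X_l$ if and only if $k = \pm l$.
\end{enumerate}
In particular, for every $N$ there are $N$ derived equivalent, pairwise non-birational unirational 3-folds in a single deformation family.
\end{main_thm*}

The first non-birational pair is $X_1$ and $X_3$ with $m = 8$. Dimension 3 is the lowest possible, because rationally connected curves and surfaces are rational.

\begin{rmks*} \
\begin{enumerate}
\item Each $X_k$ is birational to a smooth projective 3-fold with $H^3(-,\Z) = 0$; see Remark \ref{H3_vanishes}. So the invariants of Clemens--Griffiths and Artin--Mumford do not merely agree on these examples, but vanish.

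\item All the $X_k$ are irrational, so the theorem does not decide whether rationality is a derived invariant of 3-folds. Nor do we know whether the $X_k$ are stably birational to one another.
\end{enumerate}
\end{rmks*}

The proof goes as follows. In \S\ref{family} we let a finite group $G$ act on $E \times V$, where $E$ is an elliptic curve and $V$ is a rational surface. One generator of $G$ acts on $E$ as translation by a point $\tau$ of order $m$. Replacing $\tau$ with $k\tau$ gives another action, and $X_k$ is the crepant resolution of the resulting quotient. A Fourier--Mukai transform along $E$ intertwines the actions for different $k$, so the derived category does not depend on $k$. This is an equivariant form of Bridgeland's transforms for elliptic fibrations \cite{bridgeland_elliptic}.

In \S\ref{birational} we see that $X_k$ is birational to a conic bundle over a rational elliptic surface $S_k$ with a fiber of multiplicity $m$. These are surfaces of the kind used by Uehara in \cite{uehara1, uehara2}: the generic fiber of $S_k \to \P^1$ remembers $\pm k$, although the function field of $S_k$ does not. Our conic bundle degenerates along a smooth fiber of $S_k \to \P^1$, and this is enough to apply Sarkisov's theorem \cite{sarkisov1}. Thus the function field of $X_k$ remembers the conic bundle, hence the discriminant curve, hence the elliptic fibration, hence $\pm k$.

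The delicate point is the choice of $V$. An involution that acts on $E$ by $-1$ and has an isolated fixed point on $V$ would produce a singularity of type $\frac12(1,1,1)$, which has no crepant resolution. In \S\ref{surface} we arrange the action so that all such fixed points can be removed by blowing up.


\section{The family and its derived categories} \label{family}

\subsection{Preliminaries} \label{surface}

Fix an even integer $m \ge 4$, and let $\zeta = e^{2\pi i/m}$. Let
\[ D = \langle\, r, s \mid r^m = s^2 = 1,\ srs = r^{-1} \,\rangle \]
be the dihedral group of order $2m$, and let $G = D \times \langle \epsilon \rangle$, where $\epsilon$ has order 2. The subgroup $A = \langle r, \epsilon \rangle$ has order $2m$ and index 2. The remaining elements $r^j s$ and $r^j s \epsilon$ are involutions, which we call \emph{reflections}.

Let $C$ be a copy of $\P^1$ with coordinate $z$, on which $G$ acts by
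\[ r(z) = \zeta z, \qquad s(z) = 1/z, \qquad \epsilon(z) = z. \]
The quotient map $C \to C/D = \P^1$ is given by
\[ t = z^m + z^{-m}. \]
The points of $C$ with non-trivial stabilizer in $D$ are the two points over $t = \infty$, whose stabilizer is $\langle r \rangle$, and the points over $t = \pm 2$, each of which is fixed by exactly one of the elements $r^j s$.

Let $C^\circ \subset C$ be the open set where $t \ne 1, \infty$. We let $G$ act on $C^\circ \times \P^1$, with coordinates $(z,a)$, by
\begin{align}
r(z,a) &= (\zeta z,\ a), \notag \\
s(z,a) &= (1/z,\ -a), \label{action} \\
\epsilon(z,a) &= (z,\ (t-1)/a). \notag
\end{align}
The relations of $G$ hold because $t$ is invariant and the maps $a \mapsto -a$ and $a \mapsto (t-1)/a$ commute.

\begin{lem} \label{V}
There is a smooth projective surface $V$ with an action of $G$, equivariantly birational to $C^\circ \times \P^1$, on which the fixed locus of each reflection is a disjoint union of four smooth rational curves.
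\end{lem}
\begin{proof}
Embed $U = C^\circ \times \P^1$ into $\prod_{g \in G} (C \times \P^1)$ by $u \mapsto (gu)_{g \in G}$, take the closure, and let $V_0$ be its minimal resolution. Then $V_0$ is a smooth projective surface containing $U$ as an open set. The action of $G$ extends to $V_0$, and the projection $U \to C^\circ$ extends to an equivariant morphism $V_0 \to C$. Since $U \to C^\circ$ is proper, $U$ is the whole preimage of $C^\circ$.

The fixed points of a reflection on $C$ lie over $t = \pm 2$, so its fixed points on $V_0$ lie in $U$, and we can read them off from \eqref{action}. The fixed points of $r^j s$ are given by $z^2 = \zeta^j$ and $a \in \{0,\infty\}$. The fixed points of $r^j s \epsilon$ are given by $z^2 = \zeta^j$ and $a^2 = 1-t$. In either case there are exactly four. They are isolated fixed points of an involution, so it acts on their tangent spaces by $-1$.

The set of points of $V_0$ that are fixed by some reflection is therefore finite, and it is preserved by $G$. Let $V$ be the blow-up of $V_0$ at this set. A reflection fixes the exceptional curves over its own four fixed points pointwise. It fixes nothing else, because $V \to V_0$ is equivariant.
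\end{proof}

We fix such a surface $V$ for the rest of the paper.

\subsection{Description of the family} \label{description}

By a \emph{framed elliptic curve} we mean a triple $(E,\tau,\eta)$, where $E$ is an elliptic curve, $\tau \in E$ is a point of order $m$, and $\eta \in E$ is a point of order 2 that is not a multiple of $\tau$. A framing determines an action of $G$ on $E$:
\[ r(w) = w + \tau, \qquad s(w) = -w, \qquad \epsilon(w) = w + \eta. \]
The subgroup $A$ acts freely, and each reflection has four fixed points. Let $G$ act diagonally on
\[ M = E \times V. \]

\begin{lem} \label{stabilizers}
The stabilizer of any point of $M$ is either trivial or generated by a single reflection, which acts on the tangent space with eigenvalues $-1,-1,1$. The locus $Z \subset M$ of points with non-trivial stabilizer is a disjoint union of smooth curves.
\end{lem}
\begin{proof}
A stabilizer meets $A$ trivially, and $A$ has index 2, which gives the first claim. The fixed locus of a reflection on $M$ is the product of four points of $E$ and the four curves in Lemma \ref{V}, which gives the eigenvalues. The fixed loci of different reflections are disjoint by the first claim.
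\end{proof}

Let $\tilde M$ be the blow-up of $M$ along $Z$, and define
\[ X(E,\tau,\eta) := \tilde M / G. \]
Each non-trivial stabilizer on $\tilde M$ has order 2 and fixes a component of the exceptional divisor pointwise, so $X(E,\tau,\eta)$ is a smooth projective 3-fold.

\begin{prop} \label{deformation}
The 3-folds $X(E,\tau,\eta)$, for all framed elliptic curves $(E,\tau,\eta)$, are fibers of one smooth proper holomorphic family over the upper half-plane.
\end{prop}
\begin{proof}
Over the upper half-plane we have the family of framed elliptic curves
\begin{equation} \label{universal}
\bigl( \C/(\Z + \Z\omega),\ \tfrac1m,\ \tfrac\omega2 \bigr).
\end{equation}
The loci $Z$ form a smooth family over it, so we can blow them up and divide by $G$ to get a smooth proper family of 3-folds.

It remains to see that every framed elliptic curve $(E,\tau,\eta)$ occurs in \eqref{universal}. Extend $\tau$ to a basis $\tau, \sigma$ of $E[m] = H_1(E,\Z/m)$ whose intersection number is 1 modulo $m$. The two points of order 2 that are not multiples of $\tau$ are $\frac m2 \sigma$ and $\frac m2 (\sigma + \tau)$. So after replacing $\sigma$ with $\sigma + \tau$ if necessary, we have $\eta = \frac m2 \sigma$. Because $\SL_2(\Z) \to \SL_2(\Z/m)$ is surjective, the basis $\tau, \sigma$ lifts to an oriented basis of $H_1(E,\Z)$, and this identifies $(E,\tau,\eta)$ with a member of \eqref{universal}.
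\end{proof}

Now choose a framed elliptic curve $(E,\tau,\eta)$ such that $E$ does not have complex multiplication. For $k \in (\Z/m)^\times$, the triple $(E,k\tau,\eta)$ is again a framed elliptic curve, and the 3-folds in the main theorem are
\[ X_k := X(E,k\tau,\eta). \]
Multiplication by $-1$ is an isomorphism from $(E,k\tau,\eta)$ to $(E,-k\tau,\eta)$, so $X_k \cong X_{-k}$.

\subsection{Crepant resolutions and derived equivalences} \label{derived}

We write $D^G(M)$ for the bounded derived category of $G$-equivariant coherent sheaves on $M$, and we quote two results about it.

\begin{thm}[Bridgeland--King--Reid {\cite[Thm.~1.2]{bkr}}] \label{bkr}
Let a finite group $G$ act faithfully on a smooth quasi-projective 3-fold $M$, and suppose that the stabilizer of each point acts on the tangent space with determinant 1. Then $G\text{-}\!\Hilb(M)$ is a crepant resolution of $M/G$, and its derived category is equivalent to $D^G(M)$.
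\end{thm}

\begin{thm}[Ploog {\cite[Lem.~5]{ploog}}] \label{ploog}
Let a finite group $G$ act on smooth projective varieties $M$ and $M'$. If there is an equivalence $D^b(M) \cong D^b(M')$ whose kernel admits a linearization for the diagonal action of $G$ on $M \times M'$, then $D^G(M) \cong D^G(M')$.
\end{thm}

By Lemma \ref{stabilizers}, Theorem \ref{bkr} applies to $M = E \times V$. Near a singular point, $M/G$ looks like $(\C^2/\pm 1) \times \C$, and both $G\text{-}\!\Hilb(M)$ and $\tilde M/G$ are given there by the minimal resolution of the first factor. Thus they coincide, and
\begin{equation} \label{mckay}
D^b(X(E,\tau,\eta)) \cong D^G(E \times V).
\end{equation}

\begin{prop} \label{equivalence}
For every $k \in (\Z/m)^\times$ we have $D^b(X_k) \cong D^b(X_1)$.
\end{prop}
\begin{proof}
Represent $k$ by a positive integer. Since $m$ is even, $k$ is odd and prime to $2m$. Let $G$ act on $E$ through the framing $(\tau,\eta)$, and on
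\[ P = \Pic^k(E) \]
by pushing forward line bundles. Identify $P$ with $E$ by sending the line bundle $\O(w_1 + \dotsb + w_k)$ to the sum of the points $w_i$ in the group law. Then $r$ acts on $P$ as translation by $k\tau$, $\epsilon$ acts as translation by $k\eta = \eta$, and $s$ acts as $-1$. This is the action given by the framing $(k\tau,\eta)$, so \eqref{mckay} gives
\[ D^b(X_1) \cong D^G(E \times V), \qquad D^b(X_k) \cong D^G(P \times V). \]

We claim that some Poincar\'e bundle on $E \times P$ is linearizable for the diagonal action of $G$. We use the familiar normalization of a universal family by two coprime weights. Let $p\colon E \times P \to P$ be the projection. Let $\Gamma \subset E$ be the subgroup generated by $\tau$ and $\eta$, which has $2m$ points and is preserved by $G$. Choose integers $i$ and $j$ with $ik + 2jm = 1$. If $\cQ$ is any Poincar\'e bundle, then $p_* \cQ$ and $p_*(\cQ|_{\Gamma \times P})$ are vector bundles of ranks $k$ and $2m$, and we put
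\[ N(\cQ) = (\det p_* \cQ)^{\otimes i} \otimes \bigl(\det p_*(\cQ|_{\Gamma \times P})\bigr)^{\otimes j}. \]
For a line bundle $L$ on $P$ we have $N(\cQ \otimes p^* L) \cong N(\cQ) \otimes L$, and multiplication by $\lambda \in \C^\times$ on $\cQ$ induces multiplication by $\lambda$ on $N(\cQ)$. Any two Poincar\'e bundles differ by the pullback of a line bundle on $P$, and their only automorphisms are scalars. Hence there is a Poincar\'e bundle $\cP$ equipped with a trivialization of $N(\cP)$, and this pair is unique up to unique isomorphism.

For $g \in G$, the pullback $(g,g)^* \cP$ is again a Poincar\'e bundle. Because $g$ preserves $\Gamma$, there is a canonical isomorphism $N((g,g)^* \cP) \cong g^* N(\cP)$, so this line bundle inherits a trivialization. We obtain a unique isomorphism $\cP \cong (g,g)^* \cP$ that respects the trivializations. By uniqueness these isomorphisms satisfy the cocycle condition, which proves the claim.

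Now identify $P$ with $\Pic^0(E)$ by tensoring with a fixed line bundle of degree $-k$. Then $\cP$ differs from the usual Poincar\'e bundle by line bundles pulled back from the two factors, so it induces an equivalence $D^b(E) \cong D^b(P)$ by Mukai's theorem \cite{mukai}. Its exterior product with the structure sheaf of the diagonal of $V$ induces an equivalence $D^b(E \times V) \cong D^b(P \times V)$ \cite[\S5.1]{huybrechts}, and is linearized for the diagonal action. We conclude by Theorem \ref{ploog}.
\end{proof}


\section{The birational types} \label{birational}

\subsection{Rational elliptic surfaces} \label{halphen}

Let $B$ be an elliptic curve and $\beta \in B$ a point of order $m$. Let $D$ act on $B$ by $r(w) = w + \beta$ and $s(w) = -w$, and diagonally on $B \times C$. We write $S(B,\beta)$ for the minimal resolution of $(B \times C)/D$. The function $t$ defines a morphism $S(B,\beta) \to \P^1$.

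\begin{prop} \label{S}
Let $S = S(B,\beta)$.
\begin{enumerate}
\item The fibers of $S \to \P^1$ over $t \ne \pm 2, \infty$ are isomorphic to $B$. The fiber over $t = \infty$ is $m F_\infty$, where $F_\infty$ is a smooth elliptic curve. The fibers over $t = \pm 2$ are of type $I_0^*$, so each is a tree of five smooth rational curves.

\item We have $K_S \sim -F_\infty$. The fibration is relatively minimal, and $S$ is rational.

\item Suppose that $B$ does not have complex multiplication, and let $\beta' \in B$ be another point of order $m$. If there is a birational map $S(B,\beta) \dashrightarrow S(B,\beta')$ that commutes with $t$, then $\beta' = \pm \beta$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Over $t \ne \pm 2, \infty$, the group $D$ acts freely on $C$. Over $t = \infty$ the stabilizer $\langle r \rangle$ acts freely on $B$, so we get the curve $B/\langle \beta \rangle$ with multiplicity $m$. Over $t = \pm 2$ the stabilizer has order 2 and fixes four points of $B$. So the fiber of $(B \times C)/D$ is a rational curve of multiplicity 2 passing through four $A_1$ singularities, and resolving these gives a fiber of type $I_0^*$. \medskip

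(b) The 2-form $dw \wedge dz/z$ on $B \times C$ is $D$-invariant. It has no zeros, and it has simple poles along $z = 0$ and $z = \infty$. The action of $D$ is free away from finitely many points, and the resolution is crepant, so the form descends to a 2-form on $S$ with divisor $-F_\infty$. Thus $K_S$ has degree zero on every component of every fiber, so no fiber contains a $(-1)$-curve.

It also follows that $H^0(S, 2K_S) = 0$. Since $s$ acts on $H^1(B,\O_B)$ by $-1$, we have $H^1(S,\O_S) = H^1(B \times C, \O)^D = 0$. So $S$ is rational by Castelnuovo's criterion. \medskip

(c) Such a map is an isomorphism between the generic fibers, which are curves over $\C(t)$. After extending scalars to $\C(z)$, both curves become $B_{\C(z)}$, and the Galois group $D$ acts through the two given actions on $B \times C$. So we obtain an automorphism of the curve $B_{\C(z)}$ that intertwines these two actions. It has the form
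\[ w \mapsto \pm w + w_0, \qquad w_0 \in B(\C(z)), \]
and $w_0$ is constant because $C$ is rational. Compatibility with $r$ says that $\pm(w + \beta) + w_0 = (\pm w + w_0) + \beta'$, so $\beta' = \pm\beta$.
\end{proof}

\subsection{The conic bundle} \label{conic}

In this subsection and the next, we let $X = X(E,\tau,\eta)$ for an arbitrary framed elliptic curve. Let $\bar E = E/\langle \eta \rangle$. The image $\bar\tau \in \bar E$ of $\tau$ still has order $m$, so we can form the two surfaces
\[ \tilde S = S(E,\tau), \qquad S = S(\bar E, \bar\tau). \]
They are the minimal resolutions of $(E \times C)/D$ and $(E \times C)/G$. The group $G$ acts faithfully on $E \times C$, so $\C(\tilde S)$ is a quadratic extension of $\C(S)$, with Galois group $\langle \epsilon \rangle$. Choose a non-zero $u \in \C(\tilde S)$ with $\epsilon^* u = -u$, and define two elements of $\C(S)$ by
\[ f = u^2, \qquad d = (t^2-4)(t-1). \]

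\begin{prop} \label{function_field} \
\begin{enumerate}
\item $\C(X)$ is the function field of the conic $x^2 - f y^2 = d$ over $\C(S)$.
\item There is a dominant rational map $\P^3 \dashrightarrow X$ of degree 2.
\end{enumerate}
\end{prop}
\begin{proof}
Let $K = \C(E \times C)$, so that $K^G = \C(S)$, $K^D = \C(\tilde S)$, and $\C(X) = K(a)^G$. Put
\[ b = \frac{t-1}{a}, \qquad v = z^m - z^{-m}, \]
and note that $v^2 = t^2 - 4$. By \eqref{action}, the generators of $G$ act on our functions as follows:
\[ \begin{array}{c|rrrr}
 & a & b & u & v \\ \hline
r & a & b & u & v \\
s & -a & -b & u & -v \\
\epsilon & b & a & -u & v
\end{array} \]

(a) The functions
\[ x = \frac{v(a+b)}{2}, \qquad y = \frac{v(a-b)}{2u} \]
are $G$-invariant, and $x^2 - fy^2 = v^2 ab = d$. Since $x + uy = va$, we have $K(x,y) = K(a)$. So the degree of $K(a)$ over $K^G(x,y)$ is at most $[K : K^G] = |G|$. As $K^G(x,y) \subset K(a)^G$, these two fields are equal. The equation $x^2 - fy^2 = d$ is irreducible, and the field has transcendence degree 1 over $K^G$, so it is the function field of this conic. \medskip

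(b) The function $va$ is $D$-invariant, so the same degree count gives $K(a)^D = \C(\tilde S)(va)$. This is a quadratic extension of $\C(X)$, and it is purely transcendental over $\C$ by Proposition \ref{S}(b).
\end{proof}

\subsection{Analysis of the discriminant} \label{discriminant}

The Brauer class of our conic is the quaternion symbol
\[ \alpha = (f,d) \in \Br(\C(S)). \]
Let $\nu$ be a divisorial valuation of $\C(S)$, with residue field $\kappa$. Recall that the residue of $\alpha$ at $\nu$ is the class of $f^{\nu(d)} d^{-\nu(f)}$ in $\kappa^\times/\kappa^{\times 2}$, and that it depends only on $\alpha$. We say that $\alpha$ is \emph{ramified} at $\nu$ if the residue is non-trivial. In that case the conic has no smooth model over the valuation ring.

Let $F \subset S$ be the fiber over $t = 1$. It is a smooth elliptic curve, and $F \sim mF_\infty$.

\begin{lem} \label{ramification}
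The class $\alpha$ is ramified along $F$. Any other divisorial valuation at which $\alpha$ is ramified is either a component of a fiber over $t = \pm 2$ or exceptional over $S$. In particular, $F$ is the only such valuation whose residue field is not rational.
\end{lem}
\begin{proof}
Away from $t = \pm 2$, the group $G$ acts freely on $E \times C$, so $\tilde S \to S$ is an \'etale double cover there. Thus if $\nu$ is the order of vanishing along a curve in $S$ that is not contained in a fiber over $t = \pm 2$, then $\nu(f)$ is even.

If this curve is $F$, then $\nu(d) = 1$. The residue is then the class of the double cover of $F$ induced by $\tilde S \to S$. This cover is $E \to \bar E$, which is connected, so the residue is non-trivial. If the curve is $F_\infty$, then $\nu(d) = -3m$, which is even, so the residue is trivial. For all other such curves $\nu(d) = 0$, and again the residue is trivial.

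Finally, the components of the fibers over $t = \pm 2$ are rational by Proposition \ref{S}(a), and so is every exceptional curve over a smooth surface.
\end{proof}

We record how $F$ behaves under blow-ups. Let $\rho\colon T \to S$ be a birational morphism from a smooth projective surface, and let $F_T$ be the strict transform of $F$. Then $\rho$ is a sequence of blow-ups of points, and the strict transform of the smooth curve $F$ has multiplicity at most 1 at each center. So there are effective $\rho$-exceptional divisors $R$ and $R'$ such that
\begin{equation} \label{canonical}
K_T + F_T \sim \rho^*(K_S + F) + R, \qquad K_T \sim \rho^* K_S + R'.
\end{equation}

A conic bundle $W \to T$ is called \emph{standard} if it is a flat morphism of smooth projective varieties and the preimage of every prime divisor is irreducible. Its discriminant $\Delta \subset T$ is the reduced curve over which the fibers are singular. We need two theorems of Sarkisov, both of which are treated in Prokhorov's survey \cite[Thms.~3.12 and 12.2]{prokhorov}.

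\begin{thm}[Sarkisov \cite{sarkisov2, sarkisov1}] \label{sarkisov} \
\begin{enumerate}
\item Given a smooth projective surface $S$ and a smooth conic over $\C(S)$, there are a birational morphism $T \to S$ and a standard conic bundle $W \to T$ whose generic fiber is that conic.

\item Let $W \to T$ be a standard conic bundle over a rational surface, and suppose that $|4K_T + \Delta| \ne \varnothing$. Then every birational map from $W$ to another Mori fiber space $W' \to T'$, in particular to another standard conic bundle, lies over a birational map $T \dashrightarrow T'$.
\end{enumerate}
\end{thm}

Apply part (a) to the conic in Proposition \ref{function_field}. This gives a morphism $\rho\colon T \to S$ and a standard conic bundle $W \to T$, with $W$ birational to $X$.

\begin{prop} \label{rigid}
The discriminant of $W \to T$ satisfies $|4K_T + \Delta| \ne \varnothing$.
\end{prop}
\begin{proof}
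By Lemma \ref{ramification}, the divisor $\Delta - F_T$ is effective. By Proposition \ref{S}(b) we have $4K_S + F \sim (m-4) F_\infty$. So \eqref{canonical} gives
\[ 4K_T + \Delta \sim (m-4)\, \rho^* F_\infty + R + 3R' + (\Delta - F_T), \]
which is effective because $m \ge 4$.
\end{proof}

In particular, $X$ is irrational.

\begin{rmk} \label{H3_vanishes}
We have $H^3(W,\Z) = 0$, as in Sarkisov's original example. To see this, we use some standard facts collected in \cite[\S\S3 and 6]{prokhorov}. The class $\alpha$ is ramified along every component of $\Delta$. So by Lemma \ref{ramification}, the curve $\Delta$ is contained in a normal crossing divisor whose dual graph has no cycles, and whose only irrational component is $F_T$. But every connected component of the discriminant of a standard conic bundle has positive arithmetic genus. Hence $\Delta$ is connected, of arithmetic genus 1. Thus $b_3(W) = 2p_a(\Delta) - 2 = 0$, and $H^3(W,\Z)$ is torsion-free by Zagorskii's theorem \cite{zagorskii}, because $\Delta$ is connected.
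\end{rmk}

\subsection{End of the proof} \label{end}

Parts (a), (b), and (c) of the main theorem are Propositions \ref{function_field}(b), \ref{deformation}, and \ref{equivalence}, and we saw in \S\ref{description} that $X_k \cong X_{-k}$. So suppose that $X_k$ is birational to $X_l$; we must show that $k = \pm l$ in $\Z/m$. We use subscripts $k$ and $l$ for the objects of \S\ref{conic} and \S\ref{discriminant}. Thus
\[ S_k = S(\bar E, k\bar\tau), \qquad S_l = S(\bar E, l\bar\tau), \]
and these surfaces carry Brauer classes $\alpha_k, \alpha_l$ and smooth fibers $F_k, F_l$.

By Proposition \ref{rigid} and Theorem \ref{sarkisov}(b), the birational map $W_k \dashrightarrow W_l$ lies over a birational map
\[ \phi\colon S_k \dashrightarrow S_l. \]
It induces a birational map between the generic fibers, and hence an isomorphism, since they are smooth conics. So $\phi^* \alpha_l = \alpha_k$. By the last sentence of Lemma \ref{ramification}, it follows that $\phi$ identifies the valuations given by $F_k$ and $F_l$. \bigskip

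Next we show that $\phi$ respects the elliptic fibrations. Resolve $\phi$ by a smooth projective surface $T$, with birational morphisms $\rho_k\colon T \to S_k$ and $\rho_l\colon T \to S_l$. The strict transforms of $F_k$ and $F_l$ are one and the same curve $F_T$. By Proposition \ref{S}(b) we have
\[ m(K_{S_k} + F_k) \sim (m-1) F_k, \]
so by \eqref{canonical}, the moving part of the linear system $|m(K_T + F_T)|$ is $\rho_k^*\, |(m-1)F_k|$. The map that it defines is therefore the composition $T \to S_k \to \P^1$, followed by a Veronese embedding. The same holds with $l$ in place of $k$. So there is an automorphism $\gamma$ of $\P^1$ such that
\[ t \circ \phi = \gamma \circ t. \]

Both elliptic fibrations are relatively minimal, so $\phi$ is an isomorphism \cite[\S III.8]{bhpv}. By Proposition \ref{S}(a), the only multiple fiber of either surface lies over $\infty$, and the only reducible fibers lie over $\pm 2$. Hence $\gamma$ fixes $\infty$ and preserves $\{2,-2\}$, so $\gamma(t) = \pm t$. But $\phi$ takes $F_k$ to $F_l$, so $\gamma(1) = 1$, and $\gamma$ is the identity. \bigskip

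The curve $\bar E$ is isogenous to $E$, so it does not have complex multiplication, and Proposition \ref{S}(c) gives $l\bar\tau = \pm k\bar\tau$. Since $\bar\tau$ has order $m$, we conclude that $k = \pm l$ in $\Z/m$. This proves part (d).

For the last statement of the theorem, take $m = 2^n$ with $n \ge 3$. Then the $X_k$ fall into exactly $2^{n-2}$ birational classes. \qed

\end{document}
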